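\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\RN}{{\bf R}^N}
\newcommand{\SN}{{\bf S}^{N-1}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\js}{\langle v_*\rangle}
\newcommand{\gm}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\sg}{\sigma}
\newcommand{\ld}{\lambda}
\newcommand{\vp}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\bk}{{\bf k}}
\newcommand{\one}{{\bf 1}}
\newcommand{\cA}{{\cal A}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cI}{{\cal I}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\cR}{{\cal R}}
\newcommand{\cS}{{\cal S}}
\newcommand{\nm}[1]{\|#1\|_{L^1_2}}

\begin{document}

\title{On Uniform Moment Bounds and the Sharp Rate of Relaxation\\ for the Boltzmann Equation with Soft Potentials}
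\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
We study arbitrary weak solutions of the spatially homogeneous Boltzmann equation for soft potentials $(-4\le\gm<0)$, with or without angular cutoff. We prove that every moment which is finite initially is bounded uniformly in time. For kernels comparable to $|z|^\gm b(\cos\theta)$ we prove that every weak solution satisfies the entropy identity and converges to its Maxwellian in relative entropy, assuming only finite energy and entropy. For the kernels $|z|^\gm b(\cos\theta)$ with $\gm>-\min\{N,4\}$, we bound the $L^1_2$ distance to equilibrium at time $t$ by the initial energy tail at speed $t^{1/|\gm|}$. A finite moment of order $s>2$ thus gives the rate $t^{-(s-2)/|\gm|}$, and a matching lower bound shows that this exponent is optimal.
\end{abstract}

\section{Introduction}

For hard potentials with angular cutoff, the spatially homogeneous Boltzmann equation removes long energy tails at once, and relaxation is exponentially fast \cite{Mo}. For soft potentials, fast particles collide rarely. It is then not obvious that energy cannot drift to infinity as $t\to\infty$ and leave behind a Maxwellian that is too cold.

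The basic results on general weak solutions are due to Carlen, Carvalho and Lu \cite{CCL}. Extending work of Desvillettes \cite{De} and Villani \cite{Vi}, they showed for $-4\le\gm<0$ that moments grow at most linearly in time. They deduced convergence to equilibrium in time average when the initial datum has a moment of order $s>2+|\gm|$. Under an angular cutoff, for $-1\le\gm<0$ and data with a weighted entropy of order $s>10$, they constructed a solution converging at the rate $t^{-(s-10)/12}$. They also gave algebraic lower bounds, with different exponents.

Uniform bounds on $L^1$ moments have been obtained as a consequence of fast convergence, by the method of Toscani and Villani \cite{TV2}. Desvillettes and Mouhot \cite{DM} did this for mollified cutoff kernels with $\gm>-2$, bounding the moment of order $s$ for data with $2s$ moments and a weighted $L^2$ bound. He and Ji \cite{HJ} treated moderately soft potentials without cutoff. For sufficiently large $s$ they obtained a uniform bound on the moment of order $s$, and decay of the relative entropy like $t^{-(s-K-2)/(2+|\gm|)}$ with a constant $K>0$. For data close to a Maxwellian, Cao, He and Ji \cite{CHJ} obtained sharp algebraic rates between $L^2$ spaces with large weights.

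Here we proceed in the opposite order. We first bound the energy tails uniformly in time, without using any convergence. From this we derive convergence to equilibrium with no extra moment, and then the optimal rate. All three results concern every weak solution, and none requires regularity, smallness or pointwise lower bounds.

\subsection{The equation and the collision kernels}

For $N\ge2$ the equation reads
$$\p_tf(v,t)=\int_{\RN\times\SN}B(v-v_*,\sg)(f'f_*'-ff_*)\,d\sg dv_*,\eqno({\rm B})$$
where $f_*,f',f_*'$ are the values of $f(\cdot,t)$ at $v_*$ and at
$$v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sg,\qquad v_*'=\frac{v+v_*}2-\frac{|v-v_*|}2\sg .$$
We write $z=v-v_*$, $\bk=z/|z|$, $\cos\theta=\bk\cdot\sg$ and $\jv=(1+|v|^2)^{1/2}$. The kernel $B\ge0$ is a Borel function of $(|z|,\cos\theta)$. As in \cite{CCL}, our basic assumption is that for some $0<A_*,A^*<\infty$
\begin{equation}\label{H1}
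A_*\langle z\rangle^\gm\le\int_{\SN}B(z,\sg)\sin^2\theta\,d\sg\le A^*|z|^\gm,\qquad -4\le\gm<0 .
\end{equation}
The main examples are the product kernels
\begin{equation}\label{H2}
B=\Phi(|z|)\,b(\cos\theta),\quad \Phi(r)=(r_0+r)^\gm,\quad r_0\ge0,\quad 0<[b]:=\int_{\SN}b\sin^2\theta\,d\sg<\infty .
\end{equation}
For $N=3$, $r_0=0$ and $-3<\gm<0$ these include all soft inverse power laws, with or without angular cutoff.

\subsection{Weak solutions}

Put $F=ff_*$, $F'=f'f_*'$ and $\Delta\vp=\vp'+\vp_*'-\vp-\vp_*$. Unless otherwise indicated, $\int$, $\iint$ and $\iiint$ are taken with respect to $dv$, $dv_*dv$ and $d\sg dv_*dv$. Let $\|f\|_{L^1_s}=\int\jv^s|f|$ and
$$H(f)=\int f\log f,\qquad D(f)=\frac14\iiint B(F'-F)\log\frac{F'}F,\qquad \cQ(f,\vp)=-\frac14\iiint B(F'-F)\Delta\vp .$$

\noindent{\bf Definition.} {\it A nonnegative $f\in L^\infty([0,\infty);L^1_2\cap L\log L)$ is a weak solution of Eq.(B) with initial datum $f_0$ if, for all $t\ge0$ and $\vp\in C^2_b(\RN)$,}
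$$H(f(t))+\int_0^tD(f(\tau))d\tau\le H(f_0),\qquad \int\vp f(t)=\int\vp f_0+\int_0^t\cQ(f(\tau),\vp)\,d\tau .$$

These are the $H$-solutions of \cite{Vi}. By Propositions 1.1 and 1.2 of \cite{CCL}, this definition is equivalent to the one used there, weak solutions exist for every $0\le f_0\in L^1_2\cap L\log L$, and they conserve mass, momentum and energy. By the same results one may use time dependent test functions in $C^1_b(\RN\times[0,\infty))\cap L^\infty([0,\infty);C^2_b)$.

Throughout, $f_0\ge0$ has finite entropy and is normalized by $\int(1,v,|v|^2)f_0=(1,0,N)$. Its equilibrium is $M=(2\pi)^{-N/2}e^{-|v|^2/2}$. With $H(f|M)=H(f)-H(M)\ge0$ we have
\begin{equation}\label{Dint}
\int_0^\infty D(f(t))\,dt\le H(f_0|M).
\end{equation}

\subsection{The main results}

Write $\al=|\gm|$. We measure the initial energy tail by
$$E(R)=\int_{\jv\ge R}\jv^2f_0,\qquad \cE_q(R)=\int\jv^2\min\Big\{1,\frac{\jv}R\Big\}^qf_0\qquad(q>0).$$
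The function $\cE_q(R)$ is nonincreasing in $R$ and in $q$, tends to $0$ as $R\to\infty$, and satisfies
\begin{equation}\label{Eq}
R^{-q}\le\cE_q(R)\le a^q\cE_q(aR)\qquad(R,a\ge1).
\end{equation}

\begin{theorem}\label{T1}
Let $B$ satisfy \eqref{H1}, and let $f$ be any weak solution with initial datum $f_0$.

{\rm (I) (Uniform Moment Bounds).} For all $q>0$, $R\ge1$ and $t\ge0$,
\begin{equation}\label{tail}
\int_{\jv\ge R}\jv^2f(t)\le C_q\,\cE_q(R+t^{1/\al})+C_qR^{-q},
\end{equation}
and for all $s>2$,
\begin{equation}\label{mom}
\sup_{t\ge0}\|f(t)\|_{L^1_s}\le C_s\|f_0\|_{L^1_s}.
\end{equation}
Besides their index, the constants depend only on $N,\gm,A_*,A^*$ and, if $\gm<-2$, on an upper bound for $H(f_0)$.

{\rm (II) (Convergence).} As $t\to\infty$, $\jv^2f(t)\to\jv^2M$ weakly in $L^1$. For every $\ep>0$ the set $\{t\ge0:\nm{f(t)-M}>\ep\}$ has finite measure. In particular $\int_t^{t+1}\nm{f(\tau)-M}d\tau\to0$.
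\end{theorem}

\noindent{\bf Remark.} This strengthens both parts of \cite[Theorem 1]{CCL}: the factor $1+t$ in the moment bound and the hypothesis $s>2+|\gm|$ both disappear. It was conjectured in \cite{DM} that moments of $f_0$ alone might not give uniform moment bounds. For $\gm\ge-2$ our proof of (I) makes no use of entropy, so it shows that they do.

\medskip
For the usual kernels there are no exceptional times.

\begin{theorem}\label{T2}
Let $-4\le\gm<0$, and let $B$ lie between two positive multiples of a kernel of the form \eqref{H2}. Then every weak solution satisfies
\begin{equation}\label{ident}
H(f(t)|M)=\int_t^\infty D(f(\tau))\,d\tau\qquad\forall\,t\ge0 .
\end{equation}
In particular $H(f(t)|M)$ decreases to $0$, and $\nm{f(t)-M}\to0$ as $t\to\infty$.
\end{theorem}

Our last result identifies the rate.

\begin{theorem}\label{T3}
Let $f$ be any weak solution with initial datum $f_0$.

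{\rm (I) (Upper Bound).} Let $B$ have the form \eqref{H2} with $-\min\{N,4\}<\gm<0$. Then for every $q>0$
\begin{equation}\label{upper}
\nm{f(t)-M}\le C\,\cE_q(1+t^{1/\al})\qquad\forall\,t\ge0,
\end{equation}
where $C$ depends only on $N,B,q$, an upper bound for $H(f_0)$, and a majorant of $\cE_q$ that vanishes at infinity. In particular, if $f_0\in L^1_s$ with $s>2$, then
\begin{equation}\label{rate}
\nm{f(t)-M}\le C(1+t)^{-(s-2)/|\gm|},
\end{equation}
with $C$ depending only on $N,B,s$ and upper bounds for $H(f_0)$ and $\|f_0\|_{L^1_s}$.

{\rm (II) (Lower Bound).} Let $B$ satisfy \eqref{H1}, and suppose that $E(R)\le AE(2R)$ for some $A$ and all $R>0$. Then there is $c>0$ such that
\begin{equation}\label{lower}
\nm{f(t)-M}\ge c\,E(1+t^{1/\al})\qquad\forall\,t\ge0 .
\end{equation}
If moreover $B$ is as in {\rm (I)}, the reverse inequality holds with another constant.
\end{theorem}

\noindent{\bf Remarks.} (1) If $f_0$ is comparable to $|v|^{-N-s}$ at infinity and $B$ is as in (I), then $\nm{f(t)-M}$ is comparable to $(1+t)^{-(s-2)/|\gm|}$. So the exponent in \eqref{rate} is optimal. Lower bounds with this exponent appear in \cite[Theorem 5]{CCL} for two special cutoff cases.

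(2) One has $\nm{f-M}\le C_N\|f-M\|_{L^1}\log(6/\|f-M\|_{L^1})$; see \cite[Section 1.3]{CCL}. Hence $(s-2)/|\gm|$ is also the optimal exponent in unweighted $L^1$, where $s/|\gm|$ was conjectured in \cite{HJ}. The energy held in the tail is missing from the bulk, and this deficit is visible in $L^1$.

(3) We do not obtain a rate for $\gm\le-\min\{N,4\}$, and we do not know whether Theorem \ref{T2} holds under \eqref{H1} alone. The constant in \eqref{upper} involves compactness and is not explicit.

\medskip
Each theorem rests on one device. For Theorem \ref{T1} it is a weight that grows like a high power of $\jv$ below a moving threshold and equals the conserved quantity $\jv^2$ above it. Splitting velocities at a time dependent threshold goes back to Caflisch \cite{Ca}, and we control small relative velocities by entropy dissipation as in \cite{Vi,CCL}.

For Theorem \ref{T2} we show that the entropy of any Gaussian regularization of $f$ changes at a rate at most $CD(f)$. Chain rules were obtained by regularization in \cite{Er} for Maxwellian type kernels, and in \cite{CDDW} for the Landau equation under additional integrability. We work with $ff_*$ on collision spheres, as in \cite{TV1,ISV}, and use a theorem of Hartman and Watson \cite{HW}.

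For Theorem \ref{T3} we prove a Kato inequality for weak solutions. It confines $f-M$ under a Gaussian majorant, up to an error of the size of the tail, and under this majorant a quadratic estimate is available. The comparison argument is in the spirit of \cite{GPV}, and the splitting of the linearized operator is in the spirit of \cite{Mo,GMM}.

\section{Preliminary Lemmas on Collision Integrals}

Replacing $B(z,\sg)$ by $[B(z,\sg)+B(z,-\sg)]\one_{\{\theta\le\pi/2\}}$ affects neither the hypotheses nor the weak solutions, so we assume $\theta\le\pi/2$. Writing $\sg=\cos\theta\,\bk+\sin\theta\,\omega$ with a unit vector $\omega\perp\bk$, we have
$$v'-v=v_*-v_*'=-\sin^2(\theta/2)\,z+\tfrac12|z|\sin\theta\,\omega,\qquad |v'-v|=|z|\sin(\theta/2).$$
A bar denotes the average over $\omega$. In integrals over $\sg$ this average is always taken first. We put $L[\Delta\vp]=\int_{\SN}B\,\overline{\Delta\vp}\,d\sg$.

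Let $m_j$ be the supremum of $|\p^j\vp|$ on the ball with diameter $[v,v_*]$, which contains $v'$ and $v_*'$. Taylor's formula gives (cf.\ \cite[Lemma 2.1]{CCL})
\begin{equation}\label{taylor}
\begin{gathered}
|\Delta\vp|\le C\min\{m_1|z|,m_2|z|^2\}\sin\theta,\qquad |\overline{\Delta\vp}|\le Cm_2|z|^2\sin^2\theta,\\
|\overline{\vp'-\vp}|\le C(|\p\vp(v)||z|+m_2|z|^2)\sin^2\theta .
\end{gathered}
\end{equation}
We call the measure preserving involution $(v,v_*,\sg)\mapsto(v',v_*',\bk)$ the collision map.

\begin{lemma}\label{basic}
Let $B$ satisfy the upper bound in \eqref{H1}, and let $0\le f\in L^1_2$ with $D(f)<\infty$.

{\rm (I)} If $|\xi(v,v_*,\sg)|$ is invariant under the collision map, then
\begin{equation}\label{CS}
\iiint B|F'-F||\xi|\le2\sqrt{D(f)}\,\Big(\iiint BF\xi^2\Big)^{1/2}.
\end{equation}

{\rm (II)} Let $\ell>0$ and $|\vp|\le C\jv^2$. If $\iiint B|F'-F||\Delta\vp|$ and $\iiint_{|z|>\ell}BF|\overline{\Delta\vp}|$ are finite, then
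\begin{equation}\label{split}
\cQ(f,\vp)=\frac12\iint_{|z|>\ell}L[\Delta\vp]F-\frac14\iiint_{|z|\le\ell}B(F'-F)\Delta\vp .
\end{equation}
This applies to all $\vp\in C^2_b+{\bf R}\jv^2$, and for these $|\cQ(f,\vp)|\le C_\vp\nm f\sqrt{D(f)}$.
\end{lemma}

\begin{proof}
Since $(\sqrt a-\sqrt b)^2\le\frac14(a-b)\log(a/b)$, we have $\iiint B(\sqrt{F'}-\sqrt F)^2\le D(f)$, and (I) follows from the Cauchy--Schwarz inequality. On $\{|z|>\ell,\ \sin\theta>\ep\}$ the function $BF\Delta\vp$ is integrable. Apply the collision map there and let $\ep\to0$ to get \eqref{split}. The last assertion follows from \eqref{taylor}, \eqref{CS} and $\Delta\jv^2=0$.
\end{proof}

\begin{lemma}\label{gap}
If $b\ge0$ is not zero almost everywhere, then for all $g\in L^2(\SN)$
$$\iint(g(\sg)-g(\bk))^2d\sg d\bk\le C_b\iint b(\bk\cdot\sg)(g(\sg)-g(\bk))^2d\sg d\bk .$$
\end{lemma}

\begin{proof}
We may assume $b\le1$. By the Funk--Hecke formula, the form on the right is diagonal on spherical harmonics, with eigenvalues $2\int b(\cos\theta)(1-P_l(\cos\theta))d\sg$. Here $P_l$ is the zonal polynomial of degree $l$, with $|P_l|\le P_l(1)=1$. These numbers are positive for $l\ge1$ and tend to $2\int b\,d\sg>0$.
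\end{proof}

\section{Uniform Estimates of Energy Tails and Moments}

Here we prove part (I) of Theorem \ref{T1}. Fix an integer $n\ge3$ and a smooth function $\Psi$ on $[0,\infty)$, strictly increasing on $[0,1]$, with $\Psi(x)=x^n$ for $x\le1/2$ and $\Psi(x)=1$ for $x\ge1$. For $R\ge1$ let
$$\phi_R=\jv^2\Psi(\jv^2/R^2),\qquad \chi_R=\one_{\{\jv^2\le3R^2/2\}},\qquad w_R=\jv^\gm\phi_R\chi_R .$$
Constants may depend on $n$ but never on $R$. The weight $\phi_R$ is comparable to $\jv^2\min\{1,\jv/R\}^{2n}$, and
\begin{equation}\label{weight}
|\p^j_v\phi_R|\le C\jv^{-j}\phi_R\quad(j=1,2),\qquad |\p_R\phi_R|\le CR^{\al-1}w_R .
\end{equation}
The following Povzner type inequality gives damping on a set larger than the one where $\phi_R\ne\jv^2$.

\begin{lemma}\label{povzner}
For $|v|\ge|v_*|$,
$$\overline{\Delta\phi_R}\le\Big(-c\,\chi_R(v)+\frac{C\js^2}{\min\{\jv,R\}^2}\Big)\phi_R(v)\sin^2\theta .$$
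If also $|z|>\jv/6$, then
\begin{equation}\label{far}
L[\Delta\phi_R]\le-c\,w_R(v)+C\big(\jv^{-2}w_R(v)+R^{\gm-2}\phi_R(v)\big)\js^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $X=\jv^2$, $X_*=\js^2$ and $a=\sin^2(\theta/2)\le1/2$, so that $2a\le\sin^2\theta\le4a$. Then
$$\langle v'\rangle^2=X-a(X-X_*)+Y,\qquad \langle v_*'\rangle^2=X_*+a(X-X_*)-Y,$$
where $Y=|z|\sin\theta\,(v_*\cdot\omega)$. We have $\overline Y=0$ and $Y^2\le|v\wedge v_*|^2\sin^2\theta\le4aXX_*$. Put $\Theta(y)=y\Psi(y/R^2)$. Then
$$m:=\sup_{[0,2X]}|\Theta''|\le\frac{C\phi_R(v)}{X\min\{X,R^2\}} .$$
Taylor's formula in $Y$ gives $\overline{\Delta\phi_R}\le g(X_*)+4amXX_*$, where
$$g(y)=\Theta(X-a(X-y))+\Theta(y+a(X-y))-\Theta(X)-\Theta(y).$$
For $0\le y\le X$,
$$g'(y)=a\big[\Theta'(X-a(X-y))-\Theta'(y)\big]+(1-a)\big[\Theta'(y+a(X-y))-\Theta'(y)\big]\le2amX .$$
Hence $\overline{\Delta\phi_R}\le g(0)+6amXX_*$. With $x=X/R^2$, the monotonicity of $\Psi$ yields
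$$g(0)=(1-a)X[\Psi((1-a)x)-\Psi(x)]+aX[\Psi(ax)-\Psi(x)]\le-aX[\Psi(x)-\Psi(x/2)].$$
Since $\Psi(x)-\Psi(x/2)\ge c\Psi(x)$ for $x\le3/2$, the first claim follows. The second follows from it by \eqref{H1}, because $\jv/6<|z|\le\langle z\rangle\le2\jv$.
\end{proof}

\begin{lemma}\label{tails}
Under the hypotheses of Theorem \ref{T1}, for $R\ge1$ and $t\ge0$,
$$\int\phi_Rf(t)\le C\cE_{2n}(R+t^{1/\al})+CR^{\al-2n}.$$
\end{lemma}

\begin{proof}
{\bf Step 1.} Put $Y=\int\phi_Rf$ and $Z=\int w_Rf$. We show that for all large $R$
\begin{equation}\label{diff}
\cQ(f,\phi_R)\le-cZ+C\big(D(f)+R^{\gm-2}\big)Y+CR^{-2n}.
\end{equation}
We use \eqref{split} with $\ell\ge1$ to be chosen and $R\ge6\ell$. By symmetry its first term is the integral of $L[\Delta\phi_R]F$ over $\{|z|>\ell,\ |v|\ge|v_*|\}$.

If $|z|\le\jv/6$, then $\frac56\jv\le\langle\cdot\rangle\le\frac76\jv$ on the ball with diameter $[v,v_*]$. If in addition $\chi_R(v)=0$, then $\phi_R=\langle\cdot\rangle^2$ on this ball, and $\Delta\phi_R=0$. So \eqref{taylor}, \eqref{weight} and $4+\gm\ge0$ give, for $\ell<|z|\le\jv/6$,
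$$|L[\Delta\phi_R]|\le C|z|^{2+\gm}\jv^{-2}\phi_R\chi_R\le C\ell^{-2}w_R(v)\js^2 .$$
Where $|z|>\max\{\ell,\jv/6\}$ we use \eqref{far} and $\jv^{-2}\le4\ell^{-2}$. This region contains all pairs with $|v|\ge2\ell+2\sqrt{2N}$ and $|v_*|\le\sqrt{2N}$, and $f$ has mass at least $1/2$ in the ball of radius $\sqrt{2N}$. The first term of \eqref{split} is therefore at most
$$-(c-C\ell^{-2})Z+CR^{\gm-2}Y+C_\ell R^{-2n},$$
with $c,C$ independent of $\ell$. Fix $\ell$ so that $C\ell^{-2}\le c/2$.

Now let $|z|\le\ell$ and $\zeta=\jv^{-2}\phi_R\chi_R$. Since $R\ge6\ell$, the observation above shows that $\Delta\phi_R=0$ unless $\chi_R(v)=\chi_R(v_*)=1$. Thus $|\Delta\phi_R|^2\le C\zeta\zeta_*|z|^4\sin^2\theta$. As $\gm\ge-4$, we have $|z|^{4+\gm}\le C$ and $\zeta^2\le\phi_Rw_R$. By \eqref{CS} the second term of \eqref{split} is at most
$$C\sqrt{D(f)}\int\zeta f\le C\sqrt{D(f)YZ}\le\ep Z+C_\ep D(f)Y .$$
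A small $\ep$ gives \eqref{diff}.

If $\gm\ge-2$, this second term can instead be written as $\frac12\iint_{|z|\le\ell}L[\Delta\phi_R]F$. Since then $\zeta\le w_R$, and $\jv\le C\js$ for $|z|\le\ell$, it is at most $C\int\jv^{-2}w_Rf\le\ep Z+C_\ep R^{-2n}$. In that case $D(f)$ can be omitted from \eqref{diff}.

\smallskip
{\bf Step 2.} For $R<6\ell$ the lemma follows from conservation of energy. Otherwise fix $t$ and let
\begin{equation}\label{rho}
\rho(\tau)=\big(R^\al+c_0(t-\tau)\big)^{1/\al},\qquad\tau\le t .
\end{equation}
By \eqref{weight}, $|\p_\tau\phi_{\rho(\tau)}|\le Cc_0w_{\rho(\tau)}$. For small $c_0$ this is absorbed by the damping term in \eqref{diff}. Hence $y(\tau)=\int\phi_{\rho(\tau)}f(\tau)$ satisfies
$$\frac{dy}{d\tau}\le C\big(D(f(\tau))+\rho^{-\al-2}\big)y+C\rho^{-2n}.$$
We have $\int_{-\infty}^t\rho^{-m}d\tau=C_mR^{\al-m}$ for $m>\al$. Gronwall's lemma and \eqref{Dint} thus give $y(t)\le Cy(0)+CR^{\al-2n}$. Finally $y(0)\le C\cE_{2n}(R+t^{1/\al})$ by \eqref{Eq}.
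\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T1}: Uniform Moment Bounds]
Lemma \ref{tails} with $2n\ge q+4$ gives \eqref{tail}. Take $q=s$. By \eqref{tail} and \eqref{Eq},
$$\|f(t)\|_{L^1_s}=N+1+(s-2)\int_1^\infty R^{s-3}\int_{\jv\ge R}\jv^2f(t)\,dv\,dR\le C+C\int_0^\infty R^{s-3}\cE_s(R)\,dR .$$
By Fubini's theorem the last integral is a constant multiple of $\|f_0\|_{L^1_s}$.
\end{proof}

\section{Convergence to Equilibrium for General Kernels}

Once the energy is known to be tight, the compactness argument of \cite[Section 5]{CCL} applies. We use it in the following form.

\begin{lemma}\label{compact}
Let $B$ satisfy \eqref{H1}. Let $g_j\ge0$ have the mass, momentum and energy of $M$. Suppose that $\sup_jH(g_j)<\infty$, that $\sup_j\int_{\jv\ge R}\jv^2g_j\to0$ as $R\to\infty$, and that $D(g_j)\to0$. Then $\nm{g_j-M}\to0$.
\end{lemma}

\begin{proof}
Replace $B$ by $\min\{B,1\}$, which only decreases $D$. It suffices to find a subsequence converging to $M$. We may assume that $g_j\to g$ weakly in $L^1$, where $g$ has the mass, momentum and energy of $M$. Since $D$ is a convex lower semicontinuous functional of $F$, we get $D(g)=0$. Lemma \ref{gap}, applied to $\sqrt{gg_*}$ on almost every collision sphere, gives $g'g_*'=gg_*$ almost everywhere. Hence $g$ is a Maxwellian, and $g=M$.

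Let $Q^+_j=\iint Bg_j'g_{j*}'\,d\sg dv_*$ and $\nu_j=\iint Bg_{j*}\,d\sg dv_*$. For a bounded kernel, the gain term maps bounded sets of nonnegative functions in $L^1_2\cap L\log L$ to relatively compact subsets of $L^1$ (Lions \cite{Li}; see \cite[Section 5]{CCL} for this version). By \eqref{CS}, $\|Q^+_j-\nu_jg_j\|_{L^1}\to0$. Also $\nu_j$ converges pointwise to a positive function. So a subsequence of $g_j$ converges almost everywhere, and hence in $L^1_2$ by Vitali's theorem.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T1}: Convergence]
By \eqref{tail} and Lemma \ref{compact}, for each $\ep>0$ there is $\delta>0$ such that $\nm{f(t)-M}>\ep$ implies $D(f(t))>\delta$. Therefore
\begin{equation}\label{measure}
\big|\{t:\nm{f(t)-M}>\ep\}\big|\le H(f_0|M)/\delta .
\end{equation}
Note that $\delta$ depends on $f$ only through an upper bound for $H(f_0)$ and a majorant of $\cE_q$ vanishing at infinity. For $\vp\in C_c^\infty$, Lemma \ref{basic} gives
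$$\Big|\int\vp\,(f(t)-M)\Big|\le C_\vp\int_t^{t+1}\Big(\nm{f(\tau)-M}+\sqrt{D(f(\tau))}\Big)d\tau\to0 .$$
The family $\{\jv^2f(t)\}_{t\ge0}$ is relatively weakly compact in $L^1$ by \eqref{tail} and the entropy bound, so the weak convergence follows.
\end{proof}

\section{The Entropy Identity and Convergence in Relative Entropy}

Let $\Gamma_\ep$ be the centered Gaussian density with covariance $\ep^2I$, and let $f_\ep=\Gamma_\ep*f$ and $F_\ep=f_\ep f_{\ep*}$. We first study the effect of this regularization on a single collision sphere.

Let $\mathfrak m(a,a')$ be either the arithmetic mean or the logarithmic mean $(a-a')/\log(a/a')$. Both are jointly concave and lie between $\min\{a,a'\}$ and $(a+a')/2$. For $b$ as in \eqref{H2} and functions $g\ge0$ and $U$ on $\SN$, put
\begin{align*}
\cD(g)&=\iint b(\bk\cdot\sg)\,(g(\sg)-g(\bk))\log\frac{g(\sg)}{g(\bk)}\,d\sg d\bk,\\
\cI(g,U)&=\iint b(\bk\cdot\sg)\,\mathfrak m(g(\bk),g(\sg))\,(U(\sg)-U(\bk))^2\,d\sg d\bk .
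\end{align*}
For $\kappa>0$ let $P_\kappa$ be the symmetric Markov operator on $\SN$ with kernel $c_\kappa e^{\kappa\,\bk\cdot\sg}$.

\begin{lemma}\label{sphere}
If $0\le g\in L^1(\SN)$ and $U\in L^2(\SN)$ is even, then
$$\cD(P_\kappa g)\le\cD(g),\qquad \cI(g,P_\kappa U)\le C\min\{1,\kappa^4\}\,\cI(P_\kappa g,U).$$
\end{lemma}

\begin{proof}
Hartman and Watson \cite{HW} proved that $P_\kappa$ is an average of the heat operators $e^{t\Delta_{\SN}}$ with respect to a probability measure in $t$. Since $\Delta_{\SN}=\sum_{i<j}(x_i\p_j-x_j\p_i)^2$, each heat operator is an average of rotations, with respect to the heat kernel of $SO(N)$. So there is a probability measure $\pi$ on $SO(N)$ with $P_\kappa g=\int g\circ O\,d\pi(O)$. By symmetry of $P_\kappa$ this also equals $\int g\circ O^{-1}d\pi(O)$.

The functional $\cD$ is convex and rotation invariant, which gives the first claim. The functional $\cI$ is convex in $U$ and concave in $g$, so
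$$\cI(g,P_\kappa U)\le\int\cI(g,U\circ O)\,d\pi=\int\cI(g\circ O^{-1},U)\,d\pi\le\cI(P_\kappa g,U).$$
Now let $\kappa\le1$, and subtract from $U$ its mean. Since $U$ is even,
$$P_\kappa U(\bk)=c_\kappa\int(\cosh(\kappa\,\bk\cdot\sg)-1)U(\sg)\,d\sg .$$
This function has Lipschitz constant at most $C\kappa^2\|U\|_{L^2}$. Hence $\cI(g,P_\kappa U)\le C\kappa^4\|g\|_{L^1}\|U\|_{L^2}^2$. On the other hand $P_\kappa g\ge c\|g\|_{L^1}$, so Lemma \ref{gap} gives $\cI(P_\kappa g,U)\ge c\|g\|_{L^1}\|U\|_{L^2}^2$.
\end{proof}

The factor $\kappa^4$ compensates the singularity $|z|^\gm$ as long as $\gm\ge-4$.

\begin{lemma}\label{smooth}
Let $B$ have the form \eqref{H2} with $-4\le\gm<0$. Let $B_\ep=\Phi(|z|+\ep)b$, and let $D_\ep$ be its entropy dissipation. For $0\le f\in L^1$ and measurable $\psi$ of polynomial growth,
$$D_\ep(f_\ep)\le CD(f),\qquad \iiint B\,\mathfrak m(F,F')|\Delta(\Gamma_\ep*\psi)|^2\le C\iiint B_\ep\,\mathfrak m(F_\ep,F_\ep')|\Delta\psi|^2,$$
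with $C$ independent of $\ep$, $f$ and $\psi$.
\end{lemma}

\begin{proof}
Write $v=u+r\bk/2$, $v_*=u-r\bk/2$, $x=(u,r)$ and $dx=r^{N-1}drdu$. A function $U(v,v_*)$ becomes a family $U_x$ of functions of $\bk$. Convolution with $\Gamma_\ep\otimes\Gamma_\ep$ is convolution with Gaussians of covariance $\ep^2I/2$ in $u$ and $2\ep^2I$ in $z$. It therefore sends $U_x$ to
$$\int p(x,x_1)P_\kappa U_{x_1}\,dx_1,\qquad\kappa=\frac{rr_1}{2\ep^2}.$$
Here $p$ is a symmetric Markov kernel. Under $p(x,\cdot)$ the variable $r_1$ is distributed as $|r\bk+\sqrt2\ep\xi|$, with $\xi$ a standard Gaussian vector. Put $S=1+\sqrt2|\xi|$. Then $r\le S(r_1+\ep)$ and $r_1+\ep\le S(r+\ep)$, and so
$$\Phi(r_1+\ep)\le S^\al\Phi(r),\qquad \frac{\Phi(r)}{\Phi(r_1+\ep)}\le S^\al\Big(1+\frac\ep r\Big)^\al,\qquad\min\{1,\kappa\}\le S\min\Big\{1,\frac r\ep\Big\}.$$
Let $\vartheta=\min\{1,\kappa^4\}/\Phi(r_1+\ep)$. Since $\al\le4$, we obtain
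\begin{equation}\label{pbounds}
\int p\,\Phi(r_1+\ep)\,dx_1\le C\Phi(r),\qquad \Phi(r)\int p\,\vartheta\,dx_1\le C .
\end{equation}
By convexity, Lemma \ref{sphere} and \eqref{pbounds},
$$4D_\ep(f_\ep)=\int\Phi(r_1+\ep)\cD((F_\ep)_{x_1})\,dx_1\le\iint p\,\Phi(r_1+\ep)\cD(F_x)\,dx\,dx_1\le CD(f).$$
Next let $U=\psi(v)+\psi(v_*)$, which is even in $\bk$. We use the Cauchy--Schwarz inequality with \eqref{pbounds}, then Lemma \ref{sphere}, then concavity:
\begin{align*}
\int\Phi(r)\,\cI\Big(F_x,\int pP_\kappa U_{x_1}dx_1\Big)dx&\le C\iint p\,\vartheta^{-1}\cI(F_x,P_\kappa U_{x_1})\,dx\,dx_1\\
&\le C\iint p\,\Phi(r_1+\ep)\,\cI(P_\kappa F_x,U_{x_1})\,dx\,dx_1\\
&\le C\int\Phi(r_1+\ep)\,\cI((F_\ep)_{x_1},U_{x_1})\,dx_1 .
\end{align*}
This is the second inequality.
\end{proof}

For a weak solution, $t\mapsto f_\ep(y,t)$ is locally absolutely continuous, with derivative $\cQ(f,\Gamma_\ep(y-\cdot))$. The next lemma allows us to integrate this against $\log f_\ep$ with no moment beyond the energy.

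\begin{lemma}\label{fubini}
Let $f$ be a weak solution, $\ep>0$, and $|\psi(y,t)|\le C(1+|\log f_\ep(y,t)|)$. Then $\psi\,\p_tf_\ep$ is integrable on $\RN\times[0,T]$ for all $T$. Moreover $\int\psi\,\p_tf_\ep=\cQ(f,\Gamma_\ep*\psi)$ for almost every $t$ at which the integral on the right converges absolutely.
\end{lemma}

\begin{proof}
Constants here depend on $\ep$ but not on $t$. Let $\cN=1+\log(\Gamma_\ep(0)/f_\ep)\ge1$, so that $|\psi|\le C\cN$. From $|y-w|^2\le2|y-v|^2+2|v-w|^2$ and Jensen's inequality,
\begin{equation}\label{Nslow}
\cN(y)\le2\cN(v)+\ep^{-2}|y-v|^2 .
\end{equation}
In particular $\cN\le C\jv^2$, and $\cN^m\le C_m\Gamma_\ep*\cN^m$ for every $m\ge1$. By H\"older's inequality and the energy bound,
\begin{equation}\label{Nmom}
\int f\cN^m\le C_m\int f_\ep\cN^m\le C_m\int f_\ep^{(N+1)/(N+2)}\le C_m .
\end{equation}
Write $\Gamma^y=\Gamma_\ep(y-\cdot)$. We claim that
\begin{align*}
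\int\cN(y)|\Delta\Gamma^y|\,dy&\le C\sqrt{\cN\cN_*}\,|z|^2\sin\theta&&(|z|\le1),\\
\int\cN(y)|\overline{\Delta\Gamma^y}|\,dy&\le C(\cN+\cN_*)|z|^2\sin^2\theta&&(|z|>1).
\end{align*}
The first bound follows from \eqref{taylor} and \eqref{Nslow}. For the second let $d=|v'-v|$. If $d\ge1$, estimate the four terms separately by \eqref{Nslow}. If $d\le1$, expand $\Gamma^y$ to second order around $v$ and $v_*$, and use $|\overline{v'-v}|=d^2/|z|\le d^2$. In both cases the bound is $C(\cN+\cN_*)d^2$.

Since $2+\gm<2$, \eqref{Nmom} and H\"older's inequality give $\iint_{|z|>1}\cN|z|^{2+\gm}F\le C$. So \eqref{split} with $\ell=1$ and \eqref{CS} yield $\int\cN|\p_tf_\ep|\le C(1+\sqrt{D(f)})$. The same bounds justify Fubini's theorem, which shows that $\int\psi\,\p_tf_\ep$ equals the right side of \eqref{split} for $\vp=\Gamma_\ep*\psi$. Lemma \ref{basic}(II) completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
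{\bf Step 1.} Let $\mathfrak m$ be the logarithmic mean, and let $d\mu=B\,\mathfrak m(F,F')\,d\sg dv_*dv$. When $D(f)<\infty$, the measure with density $B(F'-F)$ equals $\log(F'/F)\,d\mu$, and $\int\log^2(F'/F)\,d\mu=4D(f)$.

Put $\psi_\ep=\Gamma_\ep*\log f_\ep$. Lemma \ref{smooth}, applied to the product kernel comparable to $B$, gives
$$\int|\Delta\psi_\ep|^2d\mu\le CD_\ep(f_\ep)\le CD(f).$$
So $\cQ(f,\psi_\ep)$ converges absolutely, and Lemma \ref{fubini} gives, for $s<t$,
\begin{equation}\label{Heps}
H(f_\ep(s))-H(f_\ep(t))=\frac14\int_s^t\!\!\int\log\frac{F'}F\,\Delta\psi_\ep\,d\mu\,d\tau\le C\int_s^tD(f(\tau))\,d\tau ,
\end{equation}
with $C$ independent of $\ep$.

\smallskip
{\bf Step 2.} We let $\ep\to0$ in \eqref{Heps}. By Jensen's inequality and lower semicontinuity, $H(f_\ep(t))\to H(f(t))$ for each $t$. At a Lebesgue point $v$ of $f$ with $f(v)>0$ we have $f_\ep(v+\ep y)\to f(v)$ for each $y$, and
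$$ce^{-|y|^2}f_{\ep/\sqrt2}(v)\le f_\ep(v+\ep y)\le Ce^{|y|^2/2}f_{\sqrt2\ep}(v).$$
By dominated convergence, $\psi_\ep(v)=\int\Gamma_1(y)\log f_\ep(v+\ep y)dy\to\log f(v)$. The measure $\mu$ is carried by $\{FF'>0\}$. Therefore $\Delta\psi_\ep\to\log(F'/F)$ almost everywhere for $d\mu\,d\tau$. Being bounded in $L^2(d\mu\,d\tau)$, it also converges weakly there. We conclude that
$$H(f(s))-H(f(t))=\int_s^tD(f(\tau))\,d\tau .$$

{\bf Step 3.} Now fix $\ep$ and let $t\to\infty$ in \eqref{Heps}. By Theorem \ref{T1}(II), $f_\ep(t)\to\Gamma_\ep*M$ pointwise. These functions are uniformly bounded and have bounded energy, so $H(f_\ep(t))\to H(\Gamma_\ep*M)$. Letting $\ep\to0$ afterwards, we find
$$H(f(s)|M)\le C\int_s^\infty D(f(\tau))\,d\tau\to0\qquad(s\to\infty).$$
Together with Step 2 this proves \eqref{ident}. The Csisz\'ar--Kullback inequality gives $f(t)\to M$ in $L^1$. By the conservation laws,
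\begin{equation}\label{neg}
\nm{f-M}=2\int\jv^2(M-f)^+ ,
\end{equation}
so the convergence also holds in $L^1_2$.
\end{proof}

\section{The Lower Bound on the Convergence Rate}

As in \cite[Section 6]{CCL}, we test the equation with a truncated energy. The gain comes from using \eqref{tail} in place of growing moment bounds.

\begin{proof}[\bf Proof of Theorem \ref{T3}: Lower Bound]
Choose $q$ with $2^q>A$. Then
$$\cE_q(R)\le E(R)+\sum_{j\ge0}2^{-jq}E(2^{-j-1}R)\le CE(R).$$
So the last assertion of (II) follows from (I). Moreover \eqref{Eq} and \eqref{tail} give, for $R\ge8$ and all $\tau$,
\begin{equation}\label{dbl}
R^{-q}\le CE(R),\qquad\int_{\jv\ge R/2}\jv^2f(\tau)\le CE(R).
\end{equation}
Let $\psi=\jv^2\chi(\jv/R)$, where $0\le\chi\le1$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Then $|\p^2\psi|\le C$.

Suppose $|v|\ge|v_*|$. Then $\Delta\psi=0$ unless $\jv\ge R/\sqrt2$, so assume the latter. If $|z|\le\jv/4$, and in particular if $|z|\le1$, then $\js\ge\frac34\jv\ge R/2$. If $1<|z|\le\jv/4$, we have $|z|^{2+\gm}\le\jv^{4+\gm}\le CR^\gm\jv^2\js^2$. If $|z|>\jv/4$, we have $|z|^{2+\gm}\le CR^\gm\jv^2$. Hence \eqref{split} with $\ell=1$, \eqref{CS} and \eqref{dbl} yield
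$$|\cQ(f,\psi)|\le C\big(R^{-\al}+R^{-2}\sqrt{D(f)}\big)E(R).$$
Also $\int\psi M\le CR^{-q-1}\le CE(R)/R$. Integrating in time and using \eqref{Dint},
$$\nm{f(t)-M}\ge\int\psi\,(f(t)-M)\ge E(2R)-C\big(tR^{-\al}+\sqrt t\,R^{-2}+R^{-1}\big)E(R).$$
Take $R=K(1+t^{1/\al})$ with a large constant $K$. Since $\al\le4$, the right side is at least $E(R)/(2A)\ge cE(1+t^{1/\al})$.
\end{proof}

\section{A Kato Inequality for Weak Solutions}

From now on $B$ has the form \eqref{H2} with $\al<\min\{N,4\}$. Define
$$\cA_g\vp(v)=\iint Bg_*(\vp'-\vp)\,d\sg dv_*,\qquad \int\vp\,Q(g,h)=\int h\,\cA_g\vp .$$
For integrable $b$ this is the usual bilinear operator $Q(g,h)=\iint B(g_*'h'-g_*h)\,d\sg dv_*$.

Call a smooth function $\phi(v,t)\ge0$ a weight if $\phi+|\p_t\phi|\le C\jv^2$, $|\p_v\phi|\le C\jv$ and $|\p_v^2\phi|\le C$. For a weight, \eqref{taylor} gives
\begin{equation}\label{Abound}
|\cA_g\phi(v)|\le C\jv^2\int|z|^\gm\js^2|g_*|\,dv_* .
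\end{equation}
We shall often use the elementary inequality
\begin{equation}\label{riesz}
\sup_{v_*}\int|z|^\gm|g|\,dv\le C\|g\|_{L^\infty}^{\al/N}\|g\|_{L^1}^{1-\al/N}.
\end{equation}
The first lemma is a variant of the cancellation lemma of \cite{ADVW}. Its constants are independent of $b$ and $r_0$.

\begin{lemma}\label{kernel}
Let $G$ be either $1$ or a nonnegative Schwartz function. Then $Q(g,G)=\int k_G(v,v_*)g_*\,dv_*$, where $|k_1|\le C[b]|z|^\gm$ and $|k_G|\le C[b]|z|^\gm\langle z\rangle^2$. For Schwartz $G$ and $p\ge2$,
$$\int\jv^pk_G^-\,dv\le C[b]\js^{2+\gm},\qquad\int\jv^p|k_G|\,dv\le C[b]\js^{p+\gm}.$$
In particular $\nm{Q(g,G)}\le C[b]\nm g$.
\end{lemma}

\begin{proof}
By linearity in $b$ and summation we may assume that $b$ is bounded. Put $a=\cos(\theta/2)$. The vector $v'-v_*$ has length $a|z|$ and makes the angle $\theta/2$ with $z$. Exchanging these two directions and rescaling the length, we find
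\begin{equation}\label{kG}
k_G=\int_{\SN}b\,\Big[a^{-N}\Phi(|z|/a)\,G\big(v+|z|\tan(\theta/2)\,\omega\big)-\Phi(|z|)G(v)\Big]d\sg .
\end{equation}
We have $a^{-N}\Phi(|z|/a)=\Phi(|z|)(1+O(\sin^2\theta))$ and $|\overline{G(v+d\omega)}-G(v)|\le Cd^2$. This gives the pointwise bounds.

For Schwartz $G$ and any $m$ we also have $\overline{G(v+d\omega)}-G(v)\ge-C_md^2\jv^{-m}$. This follows from Taylor's formula if $d\le1$, and from $G\ge0$ if $d\ge1$. Thus $k_G^-\le C_m[b]|z|^\gm\langle z\rangle^2\jv^{-m}$, which gives the first integral bound. The second follows from the first and from
$$\int\jv^pk_G\,dv=\iint BG\,(\langle v'\rangle^p-\jv^p)\,d\sg dv\le C[b]\int G|z|^\gm\jv^p\js^p\,dv.\qedhere$$
\end{proof}

Below, a differential inequality means its integrated form between any two times.

\begin{lemma}\label{kato}
Let $f$ be a weak solution, $\phi$ a weight, $G(v)$ a difference of nonnegative Schwartz functions, and $y=G-f$. Then
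\begin{equation}\label{K}
\frac d{dt}\int\phi y^+\le\int(\p_t\phi+\cA_f\phi)y^+-\int\phi\one_{\{y>0\}}Q(f,G)-\iiint Bf_*\phi'\big(y^+-y\one_{\{y'>0\}}\big).
\end{equation}
\end{lemma}

The last bracket equals $|y|$ if exactly one of $y,y'$ is positive, and vanishes otherwise.

\begin{proof}
Since $y^+\le|G|$, a cutoff argument using \eqref{Abound}, Lemma \ref{kernel} and Fatou's lemma reduces us to $\phi$ compactly supported in $v$.

\smallskip
{\bf Step 1.} Fix $m>2\sup|G|$. Let $g=f_\ep$ and $T=\min\{g,m\}$. We show that, uniformly in $\ep\le1$,
\begin{equation}\label{X}
X:=\iiint B_\ep\,gg_*(T'-T)^2\le C(1+D(f)).
\end{equation}
By monotone convergence we may replace $b$ in $X$ by $\min\{b,j\}$, so that $X<\infty$. Pointwise,
$$\frac{g(T-T')^2}{2m}\le\frac{(T-T')^2}2+(g-T)(T-T')=g(T-T')+\frac{T'^2-T^2}2 .$$
Multiply by $B_\ep g_*$ and integrate. By the collision map and \eqref{CS}, the first term on the right contributes at most $\sqrt{D_\ep(g)X}$. By the bound on $k_1$ and \eqref{riesz}, the second contributes at most $C\iint|z|^\gm g_*T^2\le C$. Since $D_\ep(g)\le CD(f)$, \eqref{X} follows.

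\smallskip
{\bf Step 2.} Let $\beta$ be smooth and convex, with $\beta=0$ on $(-\infty,0]$ and derivative $\dot\beta=1$ on $[\delta,\infty)$. The function $\psi^\ep=\phi\dot\beta(G-g)$ equals $\phi\dot\beta(G-T)$, and it vanishes where $g\ge m/2$. If $g>m$ and $(\psi^\ep)'\ne0$, then $|T'-T|\ge m/2$. Hence in all cases
$$|(\psi^\ep)'-\psi^\ep|\le C|T'-T|+C|v'-v|\one_{\{g\le m\}} .$$
Since $\iint|z|^{2+\gm}Tg_*\le C$, \eqref{X} gives $\iiint B_\ep F_\ep|\Delta\psi^\ep|^2\le C(1+D(f))$. By Lemma \ref{smooth} with the arithmetic mean,
$$\iiint B(F+F')|\Delta(\Gamma_\ep*\psi^\ep)|^2\le C(1+D(f)).$$
Also $\iiint B(F'-F)^2/(F+F')\le2D(f)$. Along a sequence $\ep\to0$ we have $\Gamma_\ep*\psi^\ep\to\psi:=\phi\dot\beta(y)$ almost everywhere. Apply Lemma \ref{fubini} to $\psi^\ep$ and pass to the limit, using weak convergence in $L^2$ of the measure $B(F+F')\,d\sg dv_*dv\,dt$. This gives
\begin{equation}\label{chain}
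\frac d{dt}\int\phi\beta(y)=\int\p_t\phi\,\beta(y)-\cQ(f,\psi),
\end{equation}
where the last integral converges absolutely, also with respect to time on bounded intervals.

\smallskip
{\bf Step 3.} Let $B_j=\Phi(|z|+1/j)\min\{b,j\}$, which increases to $B$, and mark the corresponding operators with $j$. Put
$$\beta^*(y)=y\dot\beta(y)-\beta(y)\in[0,\delta],\qquad d(y,y')=\beta(y)-\beta(y')-\dot\beta(y')(y-y')\ge0 .$$
Then $y(\psi'-\psi)=\beta(y)(\phi'-\phi)+\phi'\beta^*(y')-\phi\beta^*(y)-\phi'd(y,y')$. As $B_j$ is bounded,
\begin{align*}
-\cQ_j(f,\psi)&=\int\psi\,Q_j(f,y)-\int\psi\,Q_j(f,G)\\
&=\int\beta(y)\cA_{f,j}\phi+\int\phi\beta^*(y)Q_j(f,1)-\iiint B_jf_*\phi'd(y,y')-\int\psi\,Q_j(f,G).
\end{align*}
The second term is at most $C\delta$, with $C$ independent of $j$ and $\delta$. Integrate in time and let $j\to\infty$. The third term converges by monotone convergence. The left side and the first and last terms converge by dominated convergence, using \eqref{Abound} and \eqref{kG}.

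Insert the result in \eqref{chain} and let $\delta\to0$. Then $\beta(y)\to y^+$, $\dot\beta(y)\to\one_{\{y>0\}}$ and $d(y,y')\to y^+-y\one_{\{y'>0\}}$. Fatou's lemma gives \eqref{K}.
\end{proof}

\section{The Upper Bound on the Convergence Rate}

Fix $q>0$ and put
$$h=f-M,\qquad x(t)=\nm{h(t)},\qquad\cR(t)=\cE_q(1+t^{1/\al}).$$
Our aim is Lemma \ref{contract}: when $x$ is small but much larger than $\cR$, it decreases by any prescribed factor between the times $t/2$ and $t$. We begin with the error made by linearizing. Let $\cL\vp(v)=\int M_*L[\Delta\vp]\,dv_*$.

\begin{lemma}\label{nonlin}
Let $a=\min\{1-\al/N,\ (4-\al)/4,\ (N-\al)/4\}>0$. If $\nm h\le\ld\le1$ and $\vp\in C^2_b+{\bf R}\jv^2$, then
$$\Big|\cQ(f,\vp)-\int h\,\cL\vp\Big|\le C\|\p^2\vp\|_{L^\infty}\,\ld^{1+a}\big(1+\sqrt{D(f)}\big).$$
\end{lemma}

\begin{proof}
Let $\|\p^2\vp\|_{L^\infty}\le1$. Use \eqref{split} with $\ell=\sqrt\ld$, and expand $F=(M+h)(M_*+h_*)$ in its first term. The part with $MM_*$ vanishes, by \eqref{split} for $f=M$. The linear part is $\int h\,\cL\vp+O(\ld\ell^{N+2-\al})$. The quadratic part is $O(\ld^2(1+\ell^{2-\al}))$. Finally $\iint_{|z|\le\ell}F\le C\ell^N+\ld^2$. So by \eqref{CS} the second term of \eqref{split} is bounded by $C\ell^{(4-\al)/2}(\ell^{N/2}+\ld)\sqrt{D(f)}$.
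\end{proof}

Choose $a_1=\min\{a/2,\ \al/(2q)\}$. Then fix the integer $n\ge3$ in the definition of $\phi_R$ so that
\begin{equation}\label{nchoice}
2n\ge q,\qquad a_1(2n/\al-1)\ge2 .
\end{equation}
Let $p=2n+2$ and $W=\jv^pM$.

For $j\ge1$ write $b^\flat=\min\{b,j\}$ and $b^\sharp=b-b^\flat$, so that $[b^\sharp]\to0$ as $j\to\infty$. We mark the corresponding kernels and operators in the same way, and write $Q^{\flat+}$ for the gain part of $Q^\flat$. Define
$$\nu=\iint B^\flat M_*\,d\sg dv_*,\qquad\cS\vp=\cA^\sharp_M\vp-\nu\vp,\qquad\cK h=Q(h,M)+Q^{\flat+}(M,h).$$
The operator $Q^{\flat+}(M,\cdot)$ has a nonnegative kernel, given by the gain part of \eqref{kG} with $b^\flat(-\cos\theta)$ in place of $b$. So $\cK h(v)=\int k(v,u)h(u)\,du$ with $k^-\le k_M^-$, and
$$\cL\vp(v)=\cS\vp(v)+\int k(u,v)\vp(u)\,du .$$
The collision map, the exchange of $v$ and $v_*$, and $M'M_*'=MM_*$ give
\begin{equation}\label{sym}
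k(v,u)M(u)=k(u,v)M(v),\qquad V:=Q^\sharp(M,W)-\nu W=M\,\cS\langle\cdot\rangle^p .
\end{equation}
This holds first for bounded $b$, and then in general by Lemma \ref{kernel}. For $J>0$ the kernel $k_J(v,u)=(|k(v,u)|-JM(v))^+$ has the same symmetry as $k$.

\begin{lemma}\label{lyap}
There are $j,J,R_0$ and $c_1>0$ such that, for $R\ge R_0$,
\begin{align}
\cS\phi_R(v)+\int k_J(u,v)\phi_R(u)\,du&\le-c_1w_R(v)+CR^{\gm-2}\phi_R(v),\label{L1}\\
V(v)+\int k_J(v,u)W(u)\,du&\le-c_1M(v).\label{L2}
\end{align}
\end{lemma}

\begin{proof}
Since $k_J\le k+2k_M^-$ and $\phi_R\le CR^{-2n}\jv^p$, Lemma \ref{kernel} bounds the left side of \eqref{L1} by
$$\cL\phi_R(v)+CR^{-2n}\jv^{2+\gm},$$
which does not depend on $j$ or $J$. Let $|v|\ge1$. In the integral defining $\cL\phi_R$, use \eqref{far} for $|v_*|\le|v|/2$. The region $|v_*|>|v|/2$ contributes at most $CR^{-2n}\jv^{2+\gm}$, by \eqref{taylor} and the decay of $M_*$. Also $R^{-2n}\jv^{2+\gm}\le C(\jv^{-2}w_R+R^{\gm-2}\phi_R)$. So the left side of \eqref{L1} is at most $-(c-C\jv^{-2})w_R+CR^{\gm-2}\phi_R$. This proves \eqref{L1} for $|v|\ge r_1$, with $r_1$ independent of $j,J,R$.

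Let $|v|\le r_1$ and $R\ge R_0:=2(1+r_1)$. Then $\phi_R(v)=R^{-2n}\jv^p$, and $\nu(v)\ge\nu_0>0$ with $\nu_0$ independent of $j$. Write $k=k_M^\sharp+\tilde k$. By \eqref{taylor} and Lemma \ref{kernel}, $R^{2n}$ times the left side of \eqref{L1} is at most
$$-\nu_0+C[b^\sharp]+C\int\big(|\tilde k(u,v)|-JM(u)\big)^+\langle u\rangle^p\,du .$$
Fix $j$ with $C[b^\sharp]\le\nu_0/4$. Let $\widehat M=\sup_{|v|\le r_1}M(v+\cdot)$. By translation invariance $|\tilde k(u,v)|\le\Xi(u-v)$, where
$$\Xi=Q^{\flat+}(\delta_0,\widehat M)+Q^{\flat+}(\widehat M,\delta_0)+C_j|\cdot|^\gm\widehat M\in L^1_p .$$
By dominated convergence the last integral tends to $0$ as $J\to\infty$, uniformly for $|v|\le r_1$. A large $J$ therefore gives \eqref{L1}.

Multiply \eqref{L1} by $R^{2n}M(v)$ and let $R\to\infty$. Using \eqref{sym} and $p+\gm\ge0$, we obtain \eqref{L2}.
\end{proof}

\begin{lemma}\label{major}
Let $\Lambda=J/c_1$. There is $t_0$ with the following property. If $t\ge t_0$, $\cR(t)\le\ld\le1$ and $x\le\ld$ on $[t/2,t]$, then $g=(|h|-\Lambda\ld W)^+$ satisfies
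$$\nm{g(s)}\le C\big(\cR(t)+\ld^{1+a/2}\big)\qquad\forall\,s\in[3t/4,t].$$
\end{lemma}

\begin{proof}
Put $\mu=\Lambda\ld$ and $T=\ld^{-a_1}$. By \eqref{Eq}, $T\le(1+t^{1/\al})^{\al/2}$, which is at most $t/4$ for $t\ge t_0$. On $[s-T,s]\subset[t/2,t]$ we use the weight $\phi=\phi_{\rho(\tau)}$ with $\rho(\tau)=(R_0^\al+c_0(s-\tau))^{1/\al}$. As in \eqref{rho}, we take $c_0$ so small that $|\p_\tau\phi|\le c_1w_\rho$. We write Err for terms bounded by $C\ld^{1+a}(1+\sqrt{D(f)})$.

\smallskip
{\bf Step 1.} Apply \eqref{K} with $G=M\pm\mu W$. Then $y=\pm\mu W-h$ and $\nm y\le C\ld$. The functions $\jv^2y^+$ and $\jv^2h^-$ are bounded, because $f\ge0$. We make three replacements.

First, replace $\cA_f$ by $\cA_M$. By \eqref{Abound} and \eqref{riesz} this costs $C\ld^{2-\al/N}$. Second, replace $Q(f,G)$ by $Q(h,M)\pm\mu Q(M,W)$. Since $Q(M,M)=0$, this costs $C\mu\nm{Q(h,W)}\le C\ld^2$. Third, in the last term of \eqref{K} use $Bf_*\ge B^\flat M_*-B^\flat h_*^-$. By \eqref{riesz} the part with $h_*^-$ costs at most
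$$C\iint|z|^\gm\jv^2\js^2|y|\,h_*^-\le C\ld^{2-\al/N}.$$
Now $\cA_M\phi-\iint B^\flat M_*\phi'\,d\sg dv_*=\cS\phi$, and the collision map gives
$$\iiint B^\flat M_*\phi'y\one_{\{y'>0\}}=\int\phi\one_{\{y>0\}}Q^{\flat+}(M,y).$$
We obtain
\begin{equation}\label{ypm}
\frac d{d\tau}\int\phi y^+\le\int(\p_\tau\phi+\cS\phi)y^+-\int\phi\one_{\{y>0\}}(\cK h\pm\mu V)+{\rm Err}.
\end{equation}

{\bf Step 2.} With the lower sign, $y^+=(-h-\mu W)^+$. With the upper sign, $y^+-y=(h-\mu W)^+$, and Lemma \ref{nonlin} gives
$$-\frac d{d\tau}\int\phi y=-\int(\p_\tau\phi+\cS\phi)y+\int\phi\,(\cK h+\mu V)+{\rm Err}.$$
Add this to the two inequalities \eqref{ypm}. With $\Omega=\{h\ge\mu W\}\cup\{h<-\mu W\}$, a disjoint union, we get
$$\frac d{d\tau}\int\phi g\le\int(\p_\tau\phi+\cS\phi)g+\int_\Omega\phi\,(|\cK h|+\mu V)+{\rm Err}.$$
Since $|h|\le g+\mu W$ and $\|h\|_{L^1}\le\ld$, \eqref{L2} yields
$$|\cK h|+\mu V\le\int k_J(v,u)g(u)\,du+(J\ld-c_1\mu)M=\int k_J(v,u)g(u)\,du .$$
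Therefore, by \eqref{L1},
$$\frac d{d\tau}\int\phi g\le C\rho^{-\al-2}\int\phi g+{\rm Err}.$$

{\bf Step 3.} We have $\int\rho^{-\al-2}d\tau\le C$, $g\le f+M$, and $\phi_{R_0}\ge c\jv^2$. Gronwall's lemma and \eqref{Dint} give
$$\nm{g(s)}\le C\int\phi_{\rho(s-T)}\big(f(s-T)+M\big)+CT\ld^{1+a}.$$
By Lemma \ref{tails} and \eqref{nchoice}, the integral is at most $C\cR(t)+CT^{1-2n/\al}\le C\cR(t)+C\ld^2$. Finally $T\ld^{1+a}\le\ld^{1+a/2}$.
\end{proof}

We now use the classical spectral gap of the linearized operator with constant kernel (see e.g.\ \cite{BM}). If $\Pi$ is the orthogonal projection of $L^2(M\,dv)$ onto the span of $1,v_i,|v|^2$, it states that
\begin{equation}\label{WCU}
\int M(\vp-\Pi\vp)^2\le C_N\iiint MM_*(\Delta\vp)^2 .
\end{equation}

\begin{lemma}\label{contract}
For every $\eta>0$ there are $\ep_0\in(0,1)$ and $t_1$ with the following property. If $t\ge t_1$, $\cR(t)/\ep_0\le\ld\le\ep_0$ and $x\le\ld$ on $[t/2,t]$, then $x(t)\le\eta\ld$.
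\end{lemma}

\begin{proof}
Let $m\ge1$ be a large number. The constants $c,C$ below do not depend on $m$. Put $U=h/(\ld M)$ and $U_m=\max\{-m,\min\{U,m\}\}$. If $\ep_0$ is small in terms of $m$, Lemma \ref{major} gives $\nm g\le m^{-3}\ld$ on $[3t/4,t]$. Since $|U|\le\Lambda\jv^p+g/(\ld M)$, on this interval
\begin{equation}\label{Um}
\nm{M(U-U_m)}\le Cm^{-2},\qquad\int MU_m^4\le C .
\end{equation}
Consider the truncated quadratic functional
$$Z=\int M\Big(\frac12U_m^2+m|U-U_m|\Big)=\int_{-m}^m\!\int M(r-U)^+dv\,dr-\frac{m^2}2 ,$$
where the second equality uses $\int MU=0$. By \eqref{Um}, $0\le Z\le C$.

Apply \eqref{K} with $\phi=1$ and $G=(1+\ld r)M$, so that $y=\ld M(r-U)$ and $Q(f,G)=\ld(1+\ld r)Q(MU,M)$. Divide by $\ld$ and integrate over $|r|\le m$. We have $\int_{-m}^m\one_{\{U<r\}}dr=m-U_m$ and $\int Q(MU,M)=0$. The integral of $|r-U|$ over those $r\in[-m,m]$ lying between $U$ and $U'$ is at least $\frac12(U_m'-U_m)^2$. Hence
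$$\frac{dZ}{d\tau}\le\int U_mQ(MU,M)-\frac12\iiint Bf_*M(U_m'-U_m)^2+Cm^2\ld .$$
Choose a new truncation level $j$ with $[b^\sharp]\le m^{-2}$. By Lemma \ref{kernel} and \eqref{Um}, replacing $Q(MU,M)$ by $Q^\flat(MU_m,M)$ costs $C/m$. Replacing $Bf_*$ by $B^\flat M_*$ costs at most $C_jm^2\ld$. After these replacements the two main terms combine, by the usual symmetrization, into the quadratic form of the linearized operator. Decreasing $\ep_0$, we get
$$\frac{dZ}{d\tau}\le-\frac14I+\frac Cm,\qquad I=\iiint B^\flat MM_*(\Delta U_m)^2 .$$
By \eqref{Um}, $\iiint\Phi^{-1}MM_*(\Delta U_m)^2\le C$. The Cauchy--Schwarz inequality, followed by Lemma \ref{gap} for $\min\{b,1\}$ on each collision sphere, gives
$$\Big(\iiint MM_*(\Delta U_m)^2\Big)^2\le C\iiint\Phi MM_*(\Delta U_m)^2\le CI .$$
By the conservation laws and \eqref{Um}, $\int M(\Pi U_m)^2\le Cm^{-4}$. So \eqref{WCU} yields $Z\le C\sqrt I+C/m$, and therefore
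$$\frac{dZ}{d\tau}\le-cZ^2+\frac Cm\qquad\hbox{on }[3t/4,t].$$
Let $t_1=\max\{t_0,4\sqrt m\}$. Integrating over $[t-\sqrt m,t]$, we find a time in this interval at which $Z^2\le Cm^{-1/2}$. Integrating from that time to $t$ gives $Z(t)\le Cm^{-1/4}$. By \eqref{Um},
$$x(t)/\ld\le C\sqrt{Z(t)}+Cm^{-2}\le Cm^{-1/8},$$
which is at most $\eta$ for large $m$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T3}: Upper Bound]
Take $\eta=2^{-1-q/\al}$ in Lemma \ref{contract}. By \eqref{Eq}, $\eta\cR(t/2)\le\cR(t)/2$.

\smallskip
{\bf Step 1.} We find a time $t_2\ge t_1$, bounded in terms of the quantities listed in the theorem, such that $\cR(t_2)\le\ep_0^2$ and $x\le\ep_0$ on $[t_2/2,\infty)$.

By \eqref{neg} and \eqref{K} with $G=M$ and $\phi=\jv^2$,
\begin{equation}\label{lip}
x(t)\le x(s)+C_1(t-s)\qquad(s\le t),
\end{equation}
where we may take $C_1\ge1$. Let $\delta=\ep_0/(2C_1)$. If $t\ge1$ and $x(t)>\ep_0$, then $x>\ep_0/2$ on $[t-\delta,t]$. By \eqref{measure}, only a bounded number of the intervals $[2^i,2^{i+1}]$, $i\ge0$, contain such a time. So there is a bounded $t_2\ge t_1$ with $\cR(t_2)\le\ep_0^2$ and $x\le\ep_0$ on $[t_2/2,t_2]$.

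Lemma \ref{contract} with $\ld=\ep_0$ gives $x(t_2)\le\ep_0/2$. By \eqref{lip}, the bound $x\le\ep_0$ extends to the time $t_2+\delta$. Repeating this argument extends it to all later times.

\smallskip
{\bf Step 2.} For $t\ge t_2$ apply Lemma \ref{contract} with $\ld=\max\{\sup_{[t/2,t]}x,\ \cR(t)/\ep_0\}\le\ep_0$. Writing $S(t)=\sup_{[0,t]}x/\cR<\infty$, we obtain
$$\frac{x(t)}{\cR(t)}\le\frac12S(t)+\frac1{\ep_0}.$$
Hence $S(t)\le\max\{S(t_2),2/\ep_0\}$ for all $t$. Since $S(t_2)\le2(N+1)(1+t_2^{1/\al})^q$, this proves \eqref{upper}. For \eqref{rate}, take $q=s-2$ and use $\cE_{s-2}(R)\le R^{2-s}\|f_0\|_{L^1_s}$.
\end{proof}

\noindent{\bf Remark.} Theorem 3 of \cite{CCL} allows kernels that are not products, namely $K_*\langle z\rangle^\gm\le B\le b(\cos\theta)|z|^\gm$ with $b$ integrable. It concerns a solution obtained as a weak limit of the solutions for the kernels $\min\{B,i\}$, $i\to\infty$. The bounds \eqref{upper} and \eqref{rate} hold for that solution too.

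Indeed, the approximate solutions are $C^1$ in time with values in $L^1_2$, so \eqref{K} holds for them by direct computation. The integral bounds of Lemma \ref{kernel} follow by dominating the gain and loss terms separately. In the present section one takes $B^\flat=\min\{B,i\}$ and $B^\sharp=0$. All upper bounds, including the majorant $\Xi$, then come from $b|z|^\gm$. The lower bounds on $\nu$ and $I$, and the constant in \eqref{measure}, come from $K_*\langle z\rangle^\gm$. So \eqref{upper} holds uniformly in $i\ge K_*$, and it passes to the limit by weak lower semicontinuity of the norm.

\begin{thebibliography}{99}

\bibitem{ADVW} Alexandre, R.; Desvillettes, L.; Villani, C.; Wennberg, B., Entropy dissipation and long-range interactions, {\it Arch. Rational Mech. Anal.} {\bf 152} (2000), 327--355.

\bibitem{BM} Baranger, C.; Mouhot, C., Explicit spectral gap estimates for the linearized Boltzmann and Landau operators with hard potentials, {\it Rev. Mat. Iberoam.} {\bf 21} (2005), 819--841.

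\bibitem{Ca} Caflisch, R.E., The Boltzmann equation with a soft potential. I, {\it Comm. Math. Phys.} {\bf 74} (1980), 71--95.

\bibitem{CHJ} Cao, C.; He, L.-B.; Ji, J., Propagation of moments and sharp convergence rate for inhomogeneous non-cutoff Boltzmann equation with soft potentials, arXiv:2204.01394.

\bibitem{CCL} Carlen, E.A.; Carvalho, M.C.; Lu, X., On strong convergence to equilibrium for the Boltzmann equation with soft potentials, {\it J. Stat. Phys.} {\bf 135} (2009), 681--736.

\bibitem{CDDW} Carrillo, J.A.; Delgadino, M.G.; Desvillettes, L.; Wu, J., The Landau equation as a gradient flow, {\it Anal. PDE} {\bf 17} (2024), 1331--1375.

\bibitem{De} Desvillettes, L., Some applications of the method of moments for the homogeneous Boltzmann and Kac equations, {\it Arch. Rational Mech. Anal.} {\bf 123} (1993), 387--404.

\bibitem{DM} Desvillettes, L.; Mouhot, C., Large time behavior of the a priori bounds for the solutions to the spatially homogeneous Boltzmann equations with soft potentials, {\it Asymptot. Anal.} {\bf 54} (2007), 235--245.

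\bibitem{Er} Erbar, M., A gradient flow approach to the Boltzmann equation, arXiv:1603.00540.

\bibitem{GPV} Gamba, I.M.; Panferov, V.; Villani, C., Upper Maxwellian bounds for the spatially homogeneous Boltzmann equation, {\it Arch. Rational Mech. Anal.} {\bf 194} (2009), 253--282.

\bibitem{GMM} Gualdani, M.P.; Mischler, S.; Mouhot, C., Factorization of non-symmetric operators and exponential $H$-theorem, {\it M\'em. Soc. Math. Fr.} {\bf 153} (2017).

\bibitem{HW} Hartman, P.; Watson, G.S., ``Normal'' distribution functions on spheres and the modified Bessel functions, {\it Ann. Probab.} {\bf 2} (1974), 593--607.

\bibitem{HJ} He, L.-B.; Ji, J., Uniqueness and global dynamics of spatially homogeneous non cutoff Boltzmann equation with moderate soft potentials, arXiv:2106.01525.

\bibitem{ISV} Imbert, C.; Silvestre, L.; Villani, C., On the monotonicity of the Fisher information for the Boltzmann equation, arXiv:2409.01183.

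\bibitem{Li} Lions, P.-L., Compactness in Boltzmann's equation via Fourier integral operators and applications. I, {\it J. Math. Kyoto Univ.} {\bf 34} (1994), 391--427.

\bibitem{Mo} Mouhot, C., Rate of convergence to equilibrium for the spatially homogeneous Boltzmann equation with hard potentials, {\it Comm. Math. Phys.} {\bf 261} (2006), 629--672.

\bibitem{TV1} Toscani, G.; Villani, C., Sharp entropy dissipation bounds and explicit rate of trend to equilibrium for the spatially homogeneous Boltzmann equation, {\it Comm. Math. Phys.} {\bf 203} (1999), 667--706.

\bibitem{TV2} Toscani, G.; Villani, C., On the trend to equilibrium for some dissipative systems with slowly increasing a priori bounds, {\it J. Stat. Phys.} {\bf 98} (2000), 1279--1309.

\bibitem{Vi} Villani, C., On a new class of weak solutions to the spatially homogeneous Boltzmann and Landau equations, {\it Arch. Rational Mech. Anal.} {\bf 143} (1998), 273--307.

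\end{thebibliography}
\end{document}
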